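\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\epsilon}

\title{The $k$-core in high dimensions:\\
The phase transition for the $n$-cube and for $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-core of a graph is its largest subgraph of minimum degree at least $k$.
Fix $k\ge3$. For percolation on the complete graph, or on a tree of large
degree, an extensive $k$-core appears when the mean degree passes an explicit
constant $c_k$. We decide whether this mean-field value is the correct
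high-dimensional limit. For the $n$-cube it is: the $k$-core has the mean-field
density, and above $c_k$ almost all of it lies in one component. For $\Z^d$ it
is not: the critical mean degree stays bounded away from $c_k$ as $d\to\infty$,
so the $1/d$ expansion about the Bethe lattice misses the threshold already at
leading order. The large components are built by sprinkling along the short
paths that isoperimetry provides. The lower bound for $\Z^d$ uses a theorem on
polluted bootstrap percolation, which also proves a conjecture of Morris.
\end{abstract}

\section{Introduction and results}

\subsection{History}

The $k$-core of a graph is obtained by deleting vertices of degree less than
$k$ for as long as there are any. Chalupa, Leath and Reich \cite{CLR} studied
it in 1979 for percolation on a regular tree, and found that for $k\ge3$ its
density jumps at the critical point. For the random graph $G(N,c/N)$, Pittel,
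Spencer and Wormald \cite{PSW} proved that the $k$-core appears at an explicit
value $c=c_k$, with the density predicted by the Poisson branching process.
Riordan \cite{Rio} later gave a proof that follows the branching process
directly.

It is natural to ask whether this picture describes lattices of high dimension.
For ordinary percolation it does: the critical mean degree tends to $1$ both on
the $n$-cube \cite{AKS} and on $\Z^d$ \cite{Kes}. For the $k$-core the question
has been debated in physics, where the model serves as a description of jamming
\cite{SLC}. Harris and Schwarz \cite{HS} developed a $1/d$ expansion about the
tree solution, and took it as evidence that the tree transition survives on
$\Z^d$ for large $d$. On the other side, Parisi and Rizzo \cite{PR} attributed
an apparent jump in four-dimensional simulations to nucleation, and Rizzo
\cite{Riz} argued by field-theoretic methods that the tree transition is avoided
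in every finite dimension. There are rigorous results for site percolation with
$k>d$, where the $k$-core is empty for all $p<1$ by Schonmann's theorem
\cite{Sch}; see also \cite{HL} for the appearance of cores on finite lattices.
For fixed $k$ and large dimension, we know of no theorem that decides whether
the threshold tends to $c_k$, either for the cube or for $\Z^d$. In this paper
we decide both cases.

Our starting point is the paper \cite{BCHSS} of Borgs, Chayes, van der Hofstad,
Slade and Spencer on the slightly supercritical cube. They show that moderately
large clusters can be merged by sprinkling even if each connecting path is
extremely unlikely to be open, since isoperimetry supplies so many disjoint
paths that one can sum over all ways of splitting the clusters in two. This
tolerance is what the $k$-core requires. A sprinkled path does not belong to the
core, so we sprinkle a small subcube around each of its vertices as well, and
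their argument absorbs the cost.

\subsection{The mean-field threshold}

Throughout, $k\ge3$ is fixed, $\Poi(\mu)$ is a Poisson variable of mean $\mu$,
and a.a.s.\ means with probability tending to $1$ as the dimension grows. Let
\begin{equation}
 f_c(u)=\Pro(\Poi(cu)\ge k-1),\qquad
 c_k=\min_{\mu>0}\frac{\mu}{\Pro(\Poi(\mu)\ge k-1)} .
\end{equation}
The function being minimised first decreases and then increases, both strictly,
because $\Pro(\Poi(\mu)=k-1)/\Pro(\Poi(\mu)\ge k-1)$ decreases strictly from
$1$ to $0$. Let $u(c)$ be the largest fixed point of $f_c$. Then $u(c)=0$ for
$c<c_k$. At $c=c_k$ we have
\begin{equation}\label{tangent}
 f_{c_k}(u)\le u,\quad\text{with equality only at $0$ and at $u_*=u(c_k)>0$.}
\end{equation}
For $c>c_k$, the function $u(c)$ is continuous, and $f_c(u)>u$ on an open
interval whose right endpoint is $u(c)$.

The root of the $\Poi(c)$ branching process is the root of an infinite
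$(k-1)$-ary subtree with probability $u(c)$. It therefore lies in the $k$-core
with probability
\begin{equation}
 \beta(c)=\Pro\big(\Poi(c\,u(c))\ge k\big),
\end{equation}
and the expected number of core edges at the root is $c\,u(c)^2$. We also need
the point at which the mean degree of the core reaches $2(k-1)$,
\begin{equation}
 c_k^*=\inf\{c>c_k:\ c\,u(c)^2>2(k-1)\beta(c)\}.
\end{equation}
This is the threshold for $(k-1)$-orientability of $G(N,c/N)$ \cite{CSW,FR}.
For example, $c_3\approx3.35$ and $c_3^*\approx3.59$.

\subsection{Main results}

We write $K$ for the $k$-core of the open subgraph in bond percolation, and
call its components \emph{clusters}. The cube is mean-field.

\begin{theorem}[The cube]\label{cube}
Consider percolation on $\{0,1\}^n$ with $p=c/n$, where $c\ne c_k$ is fixed.
Then both $2^{-n}|K|$ and $2^{-n}$ times the size of the largest cluster of $K$
converge in probability to $\beta(c)$.
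\end{theorem}

The lattice is not. Let $p_k(d)$ be the infimum of those $p$ for which $K$ has
an infinite cluster with positive probability, for percolation on $\Z^d$.

\begin{theorem}[The lattice]\label{lattice}
For every $k\ge3$,
\begin{equation}
 c_k<\liminf_{d\to\infty}2d\,p_k(d)\le\limsup_{d\to\infty}2d\,p_k(d)\le c_k^* .
\end{equation}
Moreover, there is a $c>c_k$ such that $\Pro(0\in K)\to0$ as $d\to\infty$ when
$p=c/2d$, although $\beta(c)>0$.
\end{theorem}

The two models have the same local limit. They differ because $\Z^d$ contains
arbitrarily large empty regions, and for $c$ slightly above $c_k$ these spread
through the whole lattice. On the way they meet dense obstacles, which are rare
but far more common than the empty regions themselves.

That competition is the subject of \emph{polluted bootstrap percolation}
\cite{GM}. Each site of $\Z^d$ is independently polluted with probability $q$,
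occupied with probability $p$, and otherwise vacant. A vacant site becomes
occupied once it has $r$ occupied neighbours. Morris \cite{Mor} conjectured that
if $r<d$ and $q$ is small, then an infinite occupied component forms for every
$p>0$. Gravner and Holroyd \cite{GH} proved this for $r=2$. To our knowledge the
cases $r\ge3$ have remained open. We need $r$ proportional to $d$, and an
explicit bound on $q$.

\begin{theorem}[Polluted bootstrap percolation]\label{morris}
Let $1\le r<d$, $\Lambda=(100d)^{d+10}$ and $q\le\Lambda^{-15d}$. For every
$p>0$, the set of eventually occupied sites almost surely has an infinite
component, and it contains the origin with probability at least
$1-2\Lambda^{14d}q$.
\end{theorem}

Theorems~\ref{cube}, \ref{morris} and \ref{lattice} are proved in
Sections~\ref{s:cube}, \ref{s:poll} and \ref{s:lat}, respectively.

\subsection{A conjecture}

Theorem~\ref{lattice} does not identify the limit of $2d\,p_k(d)$, and we do not
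determine the order of the transition for fixed $d$. In spatially coupled codes
and hash tables, a peeling front keeps moving well beyond the tree threshold
\cite{KRU}, in the latter case up to the orientability threshold \cite{Wal}.
This suggests that our upper bound is the truth.

\begin{conj}
For every $k\ge3$, $\lim_{d\to\infty}2d\,p_k(d)=c_k^*$.
\end{conj}

\section{Proof of Theorem~\ref{cube}}\label{s:cube}

We write $|x|$ for the $\ell_1$-norm of a point, and measure distances in this
norm. Once a centre $x$ has been fixed, the \emph{level} of $y$ is $|y-x|$. An
edge at $y$ is \emph{inward} or \emph{outward} according as it leads to a lower
or a higher level. Both in the cube and in $\Z^d$, a vertex at level $\ell$ has
at most $\ell$ inward edges.

\subsection{The local limit and sprinkling}

We work here with general grids, for later use on $\Z^d$. By an \emph{$L$-grid}
we mean a product of $n$ paths, each with between $2$ and $L$ vertices. We keep
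$L$ fixed, and write $V$ for the number of vertices.

\begin{lemma}[Local Limit]\label{local}
Consider percolation on $\{1,\dots,L\}^n$ with fixed mean degree $c$. Given
$\delta>0$, there is a $t$ such that a.a.s.\ the graph left after $t$ rounds of
deleting all vertices of degree less than $k$ has $(\beta(c)\pm\delta)V$
vertices and $(\frac12c\,u(c)^2\pm\delta)V$ edges.
\end{lemma}

\begin{proof}
The open neighbourhood of bounded radius of a uniform vertex converges in law
to that of the $\Poi(c)$ branching process. So the expected counts, divided by
$V$, converge to their values on the tree, and these tend to $\beta(c)$ and
$\frac12c\,u(c)^2$ as $t\to\infty$. The contributions of vertices more than
$2t+2$ apart are independent, so both variances are at most $Vn^{O(t)}$.
\end{proof}

A \emph{link} between two vertex sets is a connected subgraph of minimum degree
at least $k$ that meets both. The next lemma and proposition adapt the many
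paths lemma and the sprinkling argument of \cite[Section~2]{BCHSS}.

\begin{lemma}[Many Links]\label{links}
Given $\delta>0$, there is a $C=C(k,L,\delta)$ such that, for large $n$, any
sets $S,T$ of at least $\delta V$ vertices in an $L$-grid are joined by at
least $Vn^{-C\sqrt n}$ disjoint links, each with at most $C\sqrt n$ edges.
\end{lemma}

\begin{proof}
Changing one coordinate of $y$ changes $\dist(y,S)$ by at most $L$. By the
bounded differences inequality (on the cube, by Harper's inequality), all but
$\delta V/2$ vertices lie within distance $\Delta=O(\sqrt n)$ of $S$. Thus at
least $\delta V/2$ vertices of $T$ do. Choose greedily $Vn^{-O(\sqrt n)}$ of
them, at mutual distances greater than $2(\Delta+k)$. Join each to $S$ by a
shortest path, and add a $k$-dimensional unit subcube through every vertex of
that path.
\end{proof}

Call a cluster \emph{moderately large} if it has at least $2^{n^{2/3}}$
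vertices.

\begin{prop}[Sprinkling]\label{sprinkle}
Fix $\gamma,\delta>0$. Let $D$ be a union of moderately large clusters of the
$k$-core of a subgraph of an $L$-grid. Add each edge of the grid independently
with probability at least $\gamma/n$. Then a.a.s., uniformly in the subgraph,
one cluster of the new $k$-core contains all but at most $3\delta V$ vertices
of $D$.
\end{prop}

\begin{proof}
If the conclusion fails, then the old clusters in $D$ can be divided into two
groups, each covering at least $\delta V$ vertices, so that no new cluster meets
both groups. In particular, no link between the groups has been sprinkled. By
Lemma~\ref{links} and a sum over the divisions, this has probability at most
\[
 2^{V2^{-n^{2/3}}}\exp\big[-Vn^{-C\sqrt n}(\gamma/n)^{C\sqrt n}\big],
\]
which tends to $0$ because $\sqrt n\log n=o(n^{2/3})$.
\end{proof}

\subsection{Moderately large clusters}

Lemma~\ref{local} bounds $K$ from above, but does not show that the deletions
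stop. For this we borrow from Riordan \cite{Rio} the idea of a robust tree that
reproduces itself at its leaves.

A set $R$ of vertices in generation $T$ of a rooted tree \emph{supports} the
tree if there is a complete $(k-1)$-ary subtree of depth $T$, with the same
root, whose leaves are in $R$. If $R$ contains each vertex of generation $T$
independently with probability $w$, then it supports the $\Poi(c)$ tree with
probability $f_c^T(w)$, where the exponent denotes iteration.

Fix $c_k<c'<c$, and fix $u_0<u(c')$ so close to $u(c')$ that $f_{c'}(u)>u$ on
$[v,u(c'))$ for some $v<u_0$. Given a tree, let $q_T$ be the probability that a
random subset of generation $T$ of density $u_0$ fails to support it.

\begin{lemma}[Robust Trees]\label{robust}
For large $n$ there is an integer $T\in[n^{2/3},2n^{2/3}]$ such that the
$\Poi(c')$ tree has $q_T\le4^{-n}$ with probability at least $u_0$.
\end{lemma}

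\begin{proof}
Write $f=f_{c'}$ and $3\delta=u(c')-u_0$. Since $f^m\to u(c')$ uniformly on
$[v,u_0]$, the mean value theorem gives $m$ and $w\in[v,u_0]$ with
$f^m(w)\ge u(c')-\delta$ and $(f^m)'(w)\le\delta$. Say that $R$ supports the
tree \emph{twice} if it supports the tree, and still does so after any one of
its elements is removed. By Russo's formula, a random subset of generation $m$
of density $w$ supports the tree twice with probability at least
$f^m(w)-w(f^m)'(w)\ge u_0+\delta$. The same bound holds for any larger density.
Choose $M$ so that generation $m$ has at most $M$ vertices with probability at
least $1-\delta$.

Suppose that $\Pro(q_T\le x)\ge u_0$. Let $R$ consist of the vertices of
generation $m$ whose subtrees have $q_T\le x$. With probability at least $u_0$,
the set $R$ has at most $M$ elements and supports the tree twice. A failure at
depth $T+m$ then requires two of these subtrees to fail. Hence
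\begin{equation}\label{square}
 \Pro(q_T\le x)\ge u_0\quad\Longrightarrow\quad
 \Pro(q_{T+m}\le M^2x^2)\ge u_0 .
\end{equation}
To start the recursion, let $Y_T$ be the indicator that the whole of generation
$T$ supports the tree. Then $1-q_T\le Y_T$, and the means $f^T(u_0)$ and $f^T(1)$
of these two variables both tend to $u(c')$. So
$\Pro(q_{T_0}\le\frac12M^{-2})\ge u_0$ for some $T_0$. Now \eqref{square} gives
$\Pro(q_{T_0+jm}\le M^{-2}2^{-2^j})\ge u_0$ for all $j$, which suffices.
\end{proof}

Fix this $T$, and let $p=c/n$. A tree in the cube is \emph{outward} if the edge
from each vertex to each of its children is outward.

\begin{lemma}[Embedding]\label{embed}
There is a $\gamma>0$ such that the following holds for large $n$. Fix a
centre, a level $\ell\le T$, the states of the edges within levels
$0,\dots,\ell$, and a set $S$ at level $\ell$. Then the remaining edges can be
coupled with independent $\Poi(c')$ trees indexed by $S$ so that, with
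probability at least $1-n^{-\gamma n}$, the trees cut at depth $T+1$ have
disjoint open outward copies rooted at the points of $S$.
\end{lemma}

\begin{proof}
Define $\eps$ by $c'=(1-3\eps)c$. Call a vertex $z$ with level in
$[\ell,\ell+T]$ \emph{crowded} if at least $\eps n$ of its outward neighbours
have an open inward edge that does not lead to $z$. The probability that there
is a crowded vertex is at most
\[
 2^n\cdot2^n\big((2T+1)p\big)^{\eps n}=n^{-\Omega(n)}.
\]
Build the copies level by level, one vertex at a time. When we come to $z$, its
outward edges have not been examined. Unless $z$ is crowded, at least
$(1-2\eps)n$ of them lead to unused vertices. The number of open edges among so
many dominates $\min(\Poi(c'),\eps n)$. Indeed, if each edge opens at rate $p$
for one unit of time, then new edges open at rate at least $c'$ as long as fewer
than $\eps n$ are open. So we can give $z$ a number of children that is
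$\Poi(c')$ conditionally on the past, unless that number exceeds $\eps n$. The
probability that this happens at one of the at most $2^n$ vertices is again
$n^{-\Omega(n)}$. If the construction fails, complete the trees with
independent randomness.
\end{proof}

\begin{prop}[Moderately Large Clusters]\label{moderate}
Let $c>c_k$, and let $Z$ be the number of vertices in moderately large clusters
of $K$. Then $2^{-n}Z\to\beta(c)$ in probability.
\end{prop}

\begin{proof}
Call an ordered pair $(y,z)$ of neighbours \emph{good} if, with centre $z$,
there is an open outward tree of depth $T$, rooted at $z$ and avoiding $y$, that
has $q_T\le4^{-n}$. Let $\tau(y,z)$ be the first such tree in some fixed order.
It is determined by the edges within distance $T$ of $z$. Let $R(y,z)$ be the
set of vertices $w$ in its generation $T$ for which $(w^-,w)$ is good, where
$w^-$ is the parent of $w$.

A tree rooted at $w$ that is outward for the centre $z$ is also outward for the
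centre $w$, and it avoids $w^-$. By Lemmas~\ref{robust} and \ref{embed}, the
probability that $(y,z)$ is good but $R(y,z)$ does not support $\tau(y,z)$ is
therefore at most $4^{-n}+n^{-\gamma n}$. There are $n2^n$ pairs, so a.a.s.\
$R(y,z)$ supports $\tau(y,z)$ for every good pair. Assume that this is so.

Suppose that $x$ has $k$ open edges $xz$ with $(x,z)$ good. At each such $z$
attach a $(k-1)$-ary subtree of $\tau(x,z)$ with leaves in $R(x,z)$. At each of
its leaves $w$ attach such a subtree of $\tau(w^-,w)$, and continue indefinitely.
The trees may overlap, but their union with the $k$ edges at $x$ is open and
connected, has minimum degree at least $k$, and has at least $2^T$ vertices.
Thus $x$ is counted by $Z$. By Lemma~\ref{embed} with $S=\{x\}$,
\[
 2^{-n}\Exp Z\ge\Pro(\Poi(c'u_0)\ge k)-o(1).
\]
Letting $u_0\uparrow u(c')$ and then $c'\uparrow c$ gives
$\liminf2^{-n}\Exp Z\ge\beta(c)$. By Lemma~\ref{local},
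$Z\le|K|\le(\beta(c)+\delta)2^n$ a.a.s.\ for every $\delta>0$. The two bounds
imply the proposition.
\end{proof}

\subsection{The largest cluster}

The upper bounds in Theorem~\ref{cube}, and with them the case $c<c_k$, follow
from Lemma~\ref{local}. Let $c_k<c^-<c$. Percolation at $c/n$ is the union of
percolation at $c^-/n$ and an independent sprinkling of density at least
$(c-c^-)/n$. By Propositions~\ref{moderate} and \ref{sprinkle}, a.a.s.\ $K$ has
a cluster with at least $(\beta(c^-)-4\delta)2^n$ vertices. Letting
$c^-\uparrow c$ and $\delta\downarrow0$ proves Theorem~\ref{cube}. \qed

\section{Proof of Theorem~\ref{morris}}\label{s:poll}

We prove a version that allows some dependence. Let $1\le r<d$ and
$\Lambda=(100d)^{d+10}$. We consider two independent random subsets of $\Z^d$.
The set $\Pi$ of \emph{polluted} sites is a function of independent variables
attached to sites or edges. The event $\{x\in\Pi\}$ depends only on the
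variables within distance $\Lambda/2$ of $x$, and has probability at most
$q\le\Lambda^{-15d}$. For the set of \emph{seeds}, the events
$\{x\text{ is a seed}\}$ are the translates of an increasing event of positive
probability, which depends on finitely many i.i.d.\ Bernoulli variables.

A set $U$ is \emph{stable} if each $x\in U\setminus\Pi$ is not a seed, and has
neighbours outside $U$ in fewer than $r$ coordinate directions. A set is
\emph{$\Lambda$-connected} if it is connected by steps of length at most
$\Lambda$.

\begin{prop}[Stable Sets]\label{stable}
There is a set $\Pi^*\supseteq\Pi$ with $\Pro(0\in\Pi^*)\le2\Lambda^{14d}q$
such that, almost surely:

\noindent i) every stable set is contained in $\Pi^*$;

\noindent ii) for all large $m$, every $\Lambda$-connected subset of
$\Pi^*\cap[-m,m]^d$ has diameter less than $m/2$.
\end{prop}

To deduce Theorem~\ref{morris}, take independent seeds of density $p/(1-q)$, and
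let the unpolluted seeds be occupied. The sites that are never occupied form a
stable set, so they lie in $\Pi^*$. By ii), they do not contain arbitrarily large
$*$-circuits around the origin in a coordinate plane. By planar duality, the
occupied sites percolate in that plane.

The proof of the proposition grows a box one face at a time, by induction on
the dimension as in \cite{Sch}. The difficulty is that the sites left behind in
one face pollute the next. We show that this debris cannot accumulate, because a
finite piece of it is removed by an eroding rule of Toom's type \cite{Toom}. The
decomposition into islands is a standard tool for such rules; compare
\cite{GR}.

\subsection{Islands}

Let $\ell_n=\Lambda^{(n+1)^2}$ for $n\ge0$. Put $\Pi_{\ge0}=\Pi$ and
\[
 \Pi_{\ge n+1}=\{x\in\Pi_{\ge n}:\ \ell_n<|x-y|\le\ell_{n+1}/4
 \text{ for some }y\in\Pi_{\ge n}\},
\]
and let $\Pi_n=\Pi_{\ge n}\setminus\Pi_{\ge n+1}$. By induction,
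$\{x\in\Pi_{\ge n}\}$ depends only on the variables within distance $\ell_n/2$
of $x$. So $q_n=\sup_x\Pro(x\in\Pi_{\ge n})$ obeys
$q_{n+1}\le\ell_{n+1}^dq_n^2$. Since $\sum_{m\ge1}(m+1)^22^{-m}=11$, we obtain
\begin{equation}\label{qn}
 q_n\le(q\Lambda^{11d})^{2^n}.
\end{equation}
By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{far}
 \Pi=\bigcup_n\Pi_n,\qquad \dist(0,\Pi_n)>\ell_{n+1}\ \text{ for all large }n.
\end{equation}
We condition on such a $\Pi$. By construction, $\Pi_n$ splits into
\emph{islands} of diameter at most $\ell_n$, at mutual distances greater than
$\ell_{n+1}/4$.

Let $M_j=(100d)^j$, so that $M_{r+1}\le\Lambda$ and $M_{2r+2}\le\Lambda^2$.
Define
\[
 \Pi_n^j=\{x:\dist(x,\Pi_n)\le M_j\ell_n\},\qquad \Pi^j=\bigcup_n\Pi_n^j .
\]
We will take $\Pi^*=\Pi^1$. By \eqref{qn} and $(n+1)^2+1\le3\cdot2^n$, the
unconditional probability that $0\in\Pi^1$ is at most
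$\sum_n(q\Lambda^{14d})^{2^n}\le2\Lambda^{14d}q$, as required.

\begin{lemma}[Sparse Sets]\label{sparse}
i) Let $1\le R\le\Lambda^2$. A shortest path in $\Z^d$ with $m$ steps has at
most $8R\ell_n+40m/\Lambda$ vertices that lie within distance $R\ell_i$ of
$\Pi_i$ for some $i\le n$.

\noindent ii) Each $\Lambda$-connected subset of $\bigcup_{i\le n}\Pi_i^{r+1}$
has diameter at most $4M_{r+1}\ell_n$.
\end{lemma}

\begin{proof}
The $R\ell_i$-neighbourhoods of the islands of $\Pi_i$ are at least
$\ell_{i+1}/5$ apart, and each contains at most $4R\ell_i$ vertices of the path.
Summing $4R\ell_i(1+5m/\ell_{i+1})$ over $i\le n$ gives i).

For ii), write $M=M_{r+1}$ and $\ell_{-1}=0$, and use induction on $n$. A
$\Lambda$-connected set from the lower scales has diameter at most
$4M\ell_{n-1}$, so it cannot join the neighbourhoods of two islands of $\Pi_n$.
The diameter is thus at most
$(2M+1)\ell_n+2(\Lambda+4M\ell_{n-1})\le4M\ell_n$.
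\end{proof}

Let $X^+$ denote the set of sites within distance $1$ of $X$.

\begin{lemma}[Erosion]\label{erode}
Let $0\le j\le r$ and $\sigma\in\{\pm1\}^d$. Let $X$ be a finite set such that
each $x\in X\setminus\Pi^j$ has $x-\sigma_ie_i\in X$ for at least two values of
$i$. Then $X^+\subseteq\Pi^{j+1}$.
\end{lemma}

\begin{proof}
We may take $\sigma=(1,\dots,1)$, and we call the sites $x-e_i$ the
\emph{predecessors} of $x$. Let $\Phi_n$ be obtained from
$\bigcup_{i\le n}\Pi_i^j$ by repeatedly adding all sites that have two
predecessors in the set, and let $\Phi_{-1}=\varnothing$. Induction on the
coordinate sum shows that $X\subseteq\Phi_n$ for large $n$. Put $R=10dM_j$. It
is enough to prove that
\begin{equation}\label{near}
 \dist(x,\Pi_n)\le R\ell_n\qquad\text{for all }x\in\Phi_n\setminus\Phi_{n-1}.
\end{equation}
We use induction on $n$, and then on the time at which $x$ is added.

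A site of $\Phi_n\setminus(\Phi_{n-1}\cup\Pi_n^j)$ has two predecessors that
were present before it, and at least one of them is outside $\Phi_{n-1}$. Let
$x$ be such a site. For each $i\le d$, walk from $x$ through such predecessors
outside $\Phi_{n-1}$, avoiding the step $-e_i$ whenever possible, until a site
$y^i\in\Pi_n^j$ is reached. By induction, \eqref{near} holds for all the sites
other than $x$ on these $d$ paths. These sites are connected by steps of length
at most $2$, so they are all near the same island. Hence $|y^i-y^1|\le b$, where
$b=3M_j\ell_n$.

Let $m=|x-y^1|$. The $i$th path is a shortest path with at most $m+b$ steps, and
it takes the step $-e_i$ only from sites of $\Phi_{n-1}^+$. By \eqref{near} for
the lower scales and Lemma~\ref{sparse} i),
\[
 x_i-y^i_i\le8(R+1)\ell_{n-1}+\frac{40(m+b)}{\Lambda}\le\ell_n+\frac{m+b}{2d}.
\]
Therefore $m=\sum_i(x_i-y_i^1)\le d(b+\ell_n)+(m+b)/2$. This gives
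$m\le(8d+3)M_j\ell_n$, and \eqref{near} follows.
\end{proof}

\subsection{Growing a box}

For $0\le t\le r$, put $\kappa_t=M_{r+2+t}$. A \emph{$t$-box of size $\rho$} is
a product of intervals in $d-r+t$ of the coordinates, the other coordinates
being fixed, with two properties. Its shortest side has $\rho$ sites and its
longest side has at most $3\rho$. Also, it misses $\Pi_n^{r+1}$ whenever
$\kappa_t\ell_n\ge\rho$. By Lemma~\ref{sparse} ii), the second property alone
implies that
\begin{equation}\label{small}
 \text{$\Lambda$-connected subsets of $\Pi^{r+1}$ in the box have diameter less
 than $\rho/25d$.}
\end{equation}
A subset $U$ of a box $B$ is \emph{$t$-stable in $B$} if each
$x\in U\setminus\Pi^{r-t}$ is not a seed, and has neighbours in $B\setminus U$
in fewer than $t$ coordinate directions. A $t$-box is \emph{filled} if
$U^+\subseteq\Pi^{r-t+1}$ for every $U$ that is $t$-stable in it. This is an
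increasing event, determined by the seeds in the box.

\begin{lemma}[Growth]\label{growth}
For $0\le t\le r$ there is a non-increasing function $g_t$, decaying faster than
any power, such that each $t$-box of size $\rho$ is filled with probability at
least $1-g_t(\rho)$.
\end{lemma}

\begin{proof}
A $0$-stable set lies in $\Pi^r$, so we may take $g_0=0$. Let $t\ge1$, and let
$B$ be a $t$-box of large size $\rho$. Call $z\in B$ a \emph{starting point} if
$\dist(z,\Pi_n)>4d\kappa_{t-1}\ell_n$ whenever $\kappa_t\ell_n<\rho$. By
Lemma~\ref{sparse} i), at least half of any $\rho$ consecutive sites on a line
in $B$ are starting points.

Fix a starting point $z$, and let $B_m=B\cap(z+[-m,m]^d)$. We pass from $B_m$ to
$B_{m+1}$ by adding at most $2d$ faces, one at a time, and $B_{3\rho}=B$.
Consider one such step, $B''=B'\cup A$, and let the shortest side of $B''$ have
$\rho'$ sites. Then $\rho'\ge m/3$, and no side of $B''$ exceeds $3\rho'$.
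Moreover, $B''$ misses $\Pi_n^{r+1}$ whenever $\kappa_{t-1}\ell_n\ge\rho'$. If
$\kappa_t\ell_n\ge\rho$, this is because $B$ does. Otherwise it is because $B''$
contains $z$ and has diameter at most $3d\kappa_{t-1}\ell_n$. So \eqref{small}
holds for $B''$ with $\rho'$ in place of $\rho$, and $A$ is a $(t-1)$-box of size
at least $m/3$.

Let $U$ be $t$-stable in $B$. We claim that if $A$ is filled, then
\begin{equation}\label{step}
 (U\cap B')^+\subseteq\Pi^{r-t+1}\quad\Longrightarrow\quad
 (U\cap B'')^+\subseteq\Pi^{r-t+1}.
\end{equation}
Assume the left side. If $x\in U\cap A$ is outside $\Pi^{r-t+1}$, then its
neighbour in $B'$ is outside $U$, and this uses up one direction. So $U\cap A$
is $(t-1)$-stable in $A$, and hence $U\cap B''\subseteq\Pi^{r+1}$. By
\eqref{small}, a connected component $X$ of $U\cap B''$ does not meet two
opposite faces of $B''$. We can therefore choose $\sigma$ so that
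$X-\sigma_ie_i\subseteq B''$ for each of the $d-r+t$ directions $i$ of the box.
Each $x\in X\setminus\Pi^{r-t}$ then has $x-\sigma_ie_i\in X$ for at least
$d-r+1\ge2$ values of $i$. Lemma~\ref{erode} gives \eqref{step}.

Choose $m_0$ with $2d\sum_{m\ge m_0}g_{t-1}(m/3)\le\frac12$. Say that $z$
\emph{succeeds} if $B_{m_0}$ consists of seeds and all faces added for
$m_0\le m\le\sqrt\rho$ are filled. By the Harris inequality, this has
probability at least some $\pi>0$ that does not depend on $B$ or $z$. Choose
$\lceil\sqrt\rho/7\rceil$ starting points on a line, at least $3\sqrt\rho$
apart. For large $\rho$ they succeed independently. By \eqref{step}, $B$ is
filled if one of them succeeds and all its later faces are filled. So $B$ fails
to be filled with probability at most
\[
 (1-\pi)^{\sqrt\rho/7}+6d\rho^2g_{t-1}(\sqrt\rho/3).\qedhere
\]
\end{proof}

By \eqref{far}, $[-m,m]^d$ is an $r$-box for all large $m$. Part ii) of
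Proposition~\ref{stable} is thus a consequence of \eqref{small}. By
Lemma~\ref{growth}, almost surely all large cubes $[-m,m]^d$ are filled. A
stable set meets each of them in an $r$-stable set, and this proves part i).
\qed

\section{Proof of Theorem~\ref{lattice}}\label{s:lat}

We use the following estimate for both bounds.

\begin{lemma}[Dense Subgraphs]\label{dense}
Let $p=c/2d$ with $c$ fixed. For large $d$ and $N\le2^{d^{2/3}}$, the
probability that the origin lies in an open connected subgraph with $N$ vertices
and at least $1.04N$ edges is at most $d^{-N/100}$.
\end{lemma}

\begin{proof}
A set of $N$ sites spans at most $N\log_2N$ lattice edges. This follows by
induction, since a coordinate hyperplane that splits the set into parts of sizes
$N_1\le N_2$ cuts at most $N_1$ of its edges. There are at most $4^N$ rooted
plane trees with $N$ vertices. Choosing a spanning tree and $j=\lceil N/25\rceil$
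further edges, we bound the probability by
\[
 (4c)^N\binom{\lfloor Nd^{2/3}\rfloor}{j}p^j\le C^Nd^{-N/75},
\]
where we assume, as we may, that $c\ge1$.
\end{proof}

\subsection{The upper bound}

We join the cores of finite grids, as was done for ordinary percolation in
\cite{ABS}. Let $c>c_k^*$. Choose $c'<c$ with $c'u(c')^2>2(k-1)\beta(c')$, and
then $L$ with $c^-=c'/(1-1/L)<c$. Percolation at $c^-/2d$ on $\{1,\dots,L\}^d$
has mean degree $c'$. By Lemma~\ref{local}, after a bounded number of rounds the
number of edges a.a.s.\ exceeds $k-1$ times the number of vertices by
$\Omega(L^d)$. Each later deletion removes at most $k-1$ edges, so the core of
the grid has $\Omega(L^d)$ edges. The sum of the squared degrees is a.a.s.\
$O(L^d)$, so by the Cauchy--Schwarz inequality the core has $\Omega(L^d)$
vertices. By Lemma~\ref{dense}, a.a.s.\ all but $o(L^d)$ of them lie in
moderately large clusters. Hence there is a $\gamma>0$ such that these clusters
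a.a.s.\ cover at least $\gamma L^d$ vertices.

Tile $\Z^2\times\{1,\dots,L\}^{d-2}$ by copies of the grid, and sprinkle up to
$c/2d$. Call two adjacent copies \emph{joined} if the above event holds in both,
and if, after sprinkling, one cluster of the core of their union contains all but
$\gamma L^d/3$ of the vertices in their moderately large clusters. By
Proposition~\ref{sprinkle}, this has probability $1-o(1)$. Disjoint pairs of
copies are joined independently. For large $d$, the Peierls argument therefore
gives an infinite path of joined copies. Consecutive clusters along it
intersect, so $K$ has an infinite cluster.

\subsection{A moving front}

We turn to the lower bound, beginning with a deterministic lemma. By
\eqref{tangent}, the fixed point $u_*$ is unstable from below. As a result, a
region of low density invades its surroundings, and it continues to do so
slightly above $c_k$.

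Let $Dv(w)$ be the average of a function $v$ over the $2d$ neighbours of $w$.
Given $a\in[-1,1]^d$, call a step $e\in\{\pm e_1,\dots,\pm e_d\}$ \emph{steep}
if $a\cdot e>3/4$. If $\sum_ia_i^2\le2\eps d$, then at most a fraction $2\eps$
of the steps are steep.

\begin{lemma}[Moving Front]\label{front}
Let $0<\eta\le u_*/2$. For each sufficiently small $\eps>0$ there is a $t_0$ such
that the following holds for all sufficiently small $\delta>0$, uniformly in
$d$, $a$ and $\Omega$. Let $\eps d\le\sum_ia_i^2\le2\eps d$, let
$\Omega\subseteq\Z^d$ be closed under non-steep steps, and let
$A=\{w\in\Omega:a\cdot w\le-1\}$. Define $v_0=1$ and
\begin{equation}\label{rec}
 v_{t+1}(w)=\min\big\{\chi(w),\ \delta+f_{c_k+\delta}(Dv_t(w))\big\},
\end{equation}
where $\chi=\eta$ on $A$ and $\chi=1$ elsewhere. Then $v_{jt_0}\le\eta$ on
$\{w\in\Omega:a\cdot w\le j\}$, for all integers $j\ge1$.
\end{lemma}

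\begin{proof}
Write $f=f_{c_k}$, $\Omega_b=\{w\in\Omega:a\cdot w\le b\}$ and $\theta=1/300$.
Since $f^t(1)\downarrow u_*$, there is a $t_1$ such that
$v_t\le(1+\theta/4)u_*$ for $t\ge t_1$, provided that $\delta$ is small. Here we
use that $v_t$ is non-increasing in $t$.

First consider the map $\Psi v=f(Dv)$, applied to a function with $v\le\eta$ on
$\Omega_b$ and $v\le(1+\theta/4)u_*$ everywhere. Let $t_2=\lceil1/\eps\rceil$,
and let $S$ be the sum of $a\cdot e$ over $t_2$ independent uniform steps. Then
$S$ is symmetric, $\Exp S^2\ge1$, and
$\Exp S^4\le3(\Exp S^2)^2+\Exp S^2\le4(\Exp S^2)^2$. The Paley--Zygmund
inequality gives $\Pro(S\le-\frac12)\ge9/128$. No step is steep with probability
at least $(1-2\eps)^{t_2}\ge e^{-3}$, and conditioning on this event makes $S$
stochastically smaller. So a random walk from $\Omega_{b+1/2}$ is in $\Omega_b$
at time $t_2$ with probability at least $\theta$. By \eqref{tangent},
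\[
 \Psi^{t_2}v\le D^{t_2}v\le(1-\theta)(1+\theta/4)u_*+\theta\eta
 \le(1-\theta/4)u_*\quad\text{on }\Omega_{b+1/2}.
\]
Again by \eqref{tangent}, there is a $t_3$, independent of $\eps$, with
$f^{t_3}((1-\theta/4)u_*)\le\eta/4$. At most a fraction $32t_3^2\eps$ of the
steps have $a\cdot e>1/4t_3$. Hence $\Psi^{t_2+i}v\le y_i$ on
$\Omega_{b+1/2-i/4t_3}$, where $y_0=(1-\theta/4)u_*$ and
$y_{i+1}=f(y_i+32t_3^2\eps)$. For small $\eps$ we conclude that
$\Psi^{t_2+t_3}v\le\eta/2$ on $\Omega_{b+1/4}$.

The function $f_c(u)$ is Lipschitz in both variables. So for small $\delta$, the
result of $t_2+t_3$ steps of \eqref{rec} exceeds $\Psi^{t_2+t_3}v$ by at most
$\eta/2$. Thus, from time $t_1$ on, the region where $v_t\le\eta$ advances by
$1/4$ every $t_2+t_3$ steps. Take $t_0=t_1+8(t_2+t_3)$.
\end{proof}

\subsection{The block rule}

We now fix the constants. Let $\bar c=c_k+1$, $\lambda=(32e^2(\bar c+1))^3$ and
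$\eta=\min(1/\lambda,u_*/2)$. Choose $\eps$, and then $\delta<\eps$, as in
Lemma~\ref{front}, with $\eps$ so small that
\begin{equation}\label{const}
 2\bar c\lambda\eps\le1,\qquad
 \sum_{N\ge1}(8\bar c)^N(3\bar c\eps)^{N/3}\le\eta .
\end{equation}
Let $d$ be large. Put $r=\lceil\eps d\rceil+1$ and $s=d^3$, and let $h$ be the
least even integer with $1.1^h\ge s$. Our blocks are cubes with their corners
removed:
\[
 C=[-d,d]^d,\qquad F(x)=d^{-2}\sum_ix_i^2,\qquad Q=\{x\in C:F(x)\le r+1\}.
\]
Let $\omega$ be percolation with $p=(c_k+\delta/2)/2d$. In this subsection $K$
denotes any subgraph of $\omega$ of minimum degree at least $k$. A vertex $y$ of
$K$ in $z+C$ is \emph{$z$-thick} if at least $s$ vertices can be reached from it
by paths in $K$ of length at most $h$ that stay in $z+C$. The site $z$ is
\emph{light} if $z+Q$ contains no $z$-thick vertex.

\begin{prop}[Block Rule]\label{block}
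There is an event $E$ of probability at most $(2d+1)^de^{-s}$, determined by the
edges of $\omega$ within distance $d^3$ of the origin, outside which the
following holds for every $K$. If the origin has light neighbours in $r$
coordinate directions, then it is light.
\end{prop}

\begin{proof}
We define an event $E_x$ for each $x\in Q$, and take $E=\bigcup_xE_x$. Use $x$
as the centre, and refer to the vertex $x+w$ by its position $w$. Put $a=x/d$,
so that $\sum_ia_i^2=F(x)\le2\eps d$. Let
\[
 \Omega=\{w:\ e\cdot(x+w)\le d\text{ for every steep step }e\}.
\]
Let $A=\Omega$ if $F(x)<r-1$, and $A=\{w\in\Omega:a\cdot w\le-1\}$ otherwise.
Let $W=h+ht_0$, which is $O(\log d)$. For $|w|\le W+h$, we have $w\in\Omega$ if
and only if $x+w\in C$.

\medskip\noindent\emph{Step 1: a marked forest.}
For $h<|y|\le W+h$, let $J(y)$ be the set of vertices joined to $y$ by an inward
edge of $\omega$. If $J(y)=\{w\}$, make $y$ a child of $w$. If $|J(y)|\ge2$,
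\emph{mark} every vertex of $J(y)$. A \emph{stop} is a vertex that is marked or
has a child by a steep step. A vertex is \emph{flagged} if it is the root of a
subtree of depth less than $h$, without steep steps, in which at least a third
of the vertices are stops.

All vertices at level $W$ are \emph{alive}. A vertex $w$ with $h\le|w|<W$ is
alive if both of the following hold:
\begin{itemize}
\item $w$ is marked, or has at least $k-1$ children that are alive;
\item $w\notin A$, or $w$ is flagged.
\end{itemize}
Being alive is increasing in the tree of descendants and in the marks. It does
not depend on the edges within levels $0,\dots,h$. We claim that
\begin{equation}\label{alive}
 \Pro(\text{all vertices of $Y$ are alive})\le\eta^{|Y|}
 \qquad\text{for every }Y\subseteq\Omega\text{ at level }h .
\end{equation}

\medskip\noindent\emph{Step 2: proof of \eqref{alive}.}
For each $y$, list the non-empty sets $J$ of its inward neighbours, singletons
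first. We can generate $J(y)$ from independent events $G_{y,J}$, by taking the
first $J$ whose event occurs, or $\varnothing$ if none does. The required
probabilities satisfy
\[
 \Pro(G_{y,J})\le\frac{p^{|J|}}{\Pro(J(y)=\varnothing)}\le\frac{p^{|J|}}{1-2Wp}.
\]
The forest depends only on the events with $|J|=1$. Let $M$ be the union of all
$J$ with $|J|\ge2$ for which some $G_{y,J}$ occurs, together with an independent
set $M'$ of density $\delta/2$. Then $M$ contains the marked vertices and is
independent of the forest.

We bound $M$ by a product measure, in the manner of \cite{LSS}. Fix $w$, and
let $H$ be an event that specifies $M$ on a finite set $S\not\ni w$. Let
$J\ni w$ with $|J|\ge2$, and let $H'$ make the same specification on
$S\setminus J$ only. Then $H'$ is independent of $G_{y,J}$ and of $M'\cap J$. If
$G_{y,J}$ is compatible with $H$, then $H'\cap\{J\subseteq M'\}\subseteq H$.
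Hence $\Pro(G_{y,J}\mid H)\le(2/\delta)^{|J|}\Pro(G_{y,J})$, and
\[
 \Pro(w\in M\mid H)\le\frac\delta2+4d\sum_{j\ge2}(2W)^{j-1}(2p/\delta)^j
 =\frac\delta2+O(W/d)\le\delta .
\]
So the marks are dominated by independent marks of density $\delta$, independent
of the forest.

The children of $w$ lie among the $y$ for which $G_{y,\{w\}}$ occurs. These
events are independent, and each vertex appears only once in the forest.
Exploring level by level, we see that the trees rooted at $Y$ are dominated by
independent branching random walks with $\Poi(c_k+\delta)$ offspring, uniform
steps, and independent marks of density $\delta$.

In such a branching walk, a vertex is a stop with probability at most
$\delta+2\bar c\eps\le3\bar c\eps$, independently of the non-steep steps.
Summing over subtrees and their sets of stops, we see from \eqref{const} that a
vertex is flagged with probability at most $\eta$. By induction on $t$, a vertex
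at position $w$, lying $t$ generations before level $W$, is alive with
probability at most $v_t(w)$, as defined by \eqref{rec}. For $w\in Y$ we have
$a\cdot w\le h$, and $v_{ht_0}(w)\le\eta$. This is immediate if $A=\Omega$, and
is Lemma~\ref{front} otherwise. This proves \eqref{alive}.

\medskip\noindent\emph{Step 3: the event $E_x$.}
Let $\Gamma$ be a connected subgraph of $\omega$ that contains $x$ and lies in
$C$, within levels $0,\dots,h$. Give it a spanning tree rooted at $x$. Its
\emph{defects} are:
\begin{itemize}
\item at each vertex, the inward edges of $\Gamma$ other than the edge to its
parent in the spanning tree;
\item its vertices below level $h$ that have an edge of $\omega$ leaving $C$;
\item its vertices at level $h$ that are alive.
\end{itemize}
Let $E_x$ be the event that, for some $N\ge s$, some such $\Gamma$ has $N$
vertices and at least $N/3$ defects.

We sum over spanning trees and sets of defects, with a weight $\lambda$ for each
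defect. There are at most $4^N$ shapes for the tree. A tree edge is a defect
exactly when the step from parent to child is inward, so each tree edge
contributes at most $2dp+\lambda hp\le\bar c+1$. The other inward edges at a
vertex contribute at most $(1+\lambda p)^h\le2$. Edges leaving $C$ are steep, so
the second kind of defect contributes at most $1+2\bar c\eps\lambda\le2$ per
vertex. By \eqref{alive}, the third kind contributes at most
$1+\lambda\eta\le2$ per vertex. These requirements concern disjoint sets of
edges. Therefore
\[
 \Pro(E_x)\le\sum_{N\ge s}\big(32(\bar c+1)\lambda^{-1/3}\big)^N
 =\sum_{N\ge s}e^{-2N}\le e^{-s}.
\]

\medskip\noindent\emph{Step 4: a failure of the rule implies $E$.}
Suppose that the origin has light neighbours in $r$ directions, but is not
light. Among the $0$-thick vertices of $Q$, let $x$ minimise $F$. We first show
that
\begin{equation}\label{thin}
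 \begin{gathered}
 \text{for each $w\in A$ with $|w|\le W$ there is a $z$ with $|z|\le1$}\\
 \text{such that $y=x+w$ lies in $z+C$ and is not $z$-thick.}
 \end{gathered}
\end{equation}
We have $y\in C$ and $F(y)\le F(x)+2a\cdot w/d+W^2/d^2$. If $F(x)\ge r-1$, then
$a\cdot w\le-1$, so $F(y)<F(x)$ and we can take $z=0$. If $F(x)<r-1$, then
$F(y)<r$. So $|y_i|<d$ for one of the $r$ directions $i$ in which there is a
light neighbour $z$. Then $y-z\in Q$, and \eqref{thin} holds again.

Call $w$ \emph{branching} if it has at least $k-1$ outward edges in $K$. If such
a $w$ is unmarked and $h\le|w|<W+h$, then these edges lead to children of $w$.
Each of those has just one inward edge in $\omega$, and so is branching as well.

Next, every branching $w\in A$ with $h\le|w|<W$ is flagged. To see this, grow a
subtree from $w$ by following the outward edges of $K$ from every vertex that is
not a stop. Let $N_j$ be the number of its vertices up to depth $j$. The subtree
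has no steep steps, so up to depth $h$ it stays in the cube $z+C$ of
\eqref{thin}. Thus $N_h<s\le1.1^h$, and $N_{j+1}\le1.1N_j$ for some $j<h$. Each
vertex that is not a stop has at least two children, so at least $0.45N_j$ of the
first $N_j$ vertices are stops. Hence $w$ is flagged. By downward induction on
the level, every branching vertex with level in $[h,W]$ is alive.

Finally, let $\Gamma$ be the component of $x$ in the part of $K$ that lies in
$C$ and within levels $0,\dots,h$. It has $N\ge s$ vertices, because $x$ is
$0$-thick. All inward edges of $K$ at its vertices belong to $\Gamma$. Call a
vertex of $\Gamma$ \emph{special} if it has at least two inward edges in
$\Gamma$, or is a defect of the second or third kind. If there are $N'$ special
vertices, then there are at least $N'$ defects. A vertex at level $h$ with at
most one inward edge in $\Gamma$ is branching, hence alive, hence special. So
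each non-special vertex lies below level $h$ and has at least two outward edges
in $\Gamma$. It follows that $\Gamma$ has at least $2(N-N')$ edges, of which at
least $N-2N'$ are defects. Since $\max(N',N-2N')\ge N/3$, the event $E_x$
occurs.
\end{proof}

\subsection{The lower bound}

Let $c=c_k+\delta/4$. We obtain percolation at $c/2d$ by erasing each edge of
$\Z^d$ with a suitable positive probability, independently of $\omega$, and
keeping the edges of $\omega$ that are not erased. Let $K$ be its core.

Call $z$ a seed if every edge in $z+C$ is erased. Every seed is light. Call $z$
polluted if the translate of $E$ to $z$ occurs, or if $z$ lies in a connected
subgraph of $\omega$ with $N\in[s,s^3]$ vertices and at least $1.04N$ edges.
This event depends only on the edges of $\omega$ within distance $d^9$ of $z$.
By Proposition~\ref{block} and Lemma~\ref{dense}, its probability is at most
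$q=e^{-d^3/2}$. Since $\Lambda^{15d}=e^{O(d^2\log d)}$,
Proposition~\ref{stable} applies for large $d$. By Proposition~\ref{block}, the
sites that are not light form a stable set, so they lie in $\Pi^*$.

Let $K(y,j)$ be the ball of radius $j$ about $y$ in the graph $K$. If
$y\in K\setminus\Pi^*$, then $y$ is light, so $|K(y,h)|<s\le1.21^{h/2}$. Hence
$|K(y,j+1)|\le1.21\,|K(y,j)|$ for some $j$ with $h/2\le j<h$. Put
$B(y)=K(y,j+1)$. The minimum degree is at least $3$, so
\begin{equation}\label{ball}
 h/2+1\le|B(y)|<s,\qquad B(y)\text{ spans at least }1.23\,|B(y)|\text{ edges}.
\end{equation}
By Lemma~\ref{dense}, it follows that
\[
 \Pro(0\in K)\le\Pro(0\in\Pi^*)+\sum_{N\ge1}d^{-N/100}\longrightarrow0 .
\]

Suppose now that $K$ has an infinite cluster, and take an infinite geodesic in
it. We claim that every stretch of $s(2h+1)$ consecutive vertices of the geodesic
meets $\Pi^*$. If one does not, choose $s$ of its vertices $y$, spaced $2h+1$
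apart. The sets $B(y)$ are disjoint. By \eqref{ball}, their union with the
stretch is a connected graph with $N$ vertices, where
$s\le N\le5\sum_y|B(y)|\le s^3$, and it has at least
\[
 N-1+0.23\sum_y|B(y)|\ge1.04N
\]
edges. Its vertices are therefore polluted, which is impossible since
$\Pi\subseteq\Pi^*$.

The claim shows that $\Pi^*$ has an infinite $\Lambda$-connected subset, which
contradicts Proposition~\ref{stable} ii). So $2d\,p_k(d)\ge c_k+\delta/4$ for
all large $d$, and Theorem~\ref{lattice} is proved. \qed

\end{document}
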